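\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\ZZ{\mathbb{Z}}
\def\NN{\mathbb{N}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\OO{\mathcal{O}}
\def\KK{\mathcal{K}}
\def\BB{\mathbf{B}}
\def\ii{\mathbf{i}}
\def\jj{\mathbf{j}}
\def\wnot{w_\mathrm{o}}
\def\wt{\operatorname{wt}}
\def\diag{\operatorname{diag}}
\def\rad{\operatorname{rad}}

\begin{document}

\addtocounter{section}{-1}

\title[Noncommutative total positivity and the canonical basis]
{Noncommutative total positivity and the canonical basis for $GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

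\tableofcontents

\section{Introduction}

In this paper we construct a canonical basis for the general linear group over noncommutative rings, and we prove that total positivity determines it.

In the commutative theory canonical bases came first. G.~Lusztig \cite{l1} used them to develop total positivity in reductive groups. A.~Berenstein, S.~Fomin and A.~Zelevinsky \cite{bfz,fz} then studied factorizations of a matrix into elementary Jacobi matrices, whose parameters serve as coordinates on double Bruhat cells. One may ask whether the basis can be recovered from the coordinates. The simplest proposal is due to P.~Sherman and A.~Zelevinsky \cite{sz} and to V.~Fock and A.~Goncharov \cite{fg}. Consider the functions that are Laurent polynomials with nonnegative integer coefficients in every coordinate system. Those which are not a sum of two such functions should form a basis.

For commutative cluster algebras this is false in general. K.~Lee, L.~Li and A.~Zelevinsky \cite{llz} showed that it fails in every wild case of rank two. T.~Mandel \cite{m} characterized the theta functions of \cite{ghkk} in a similar way, but only after adding formal expansions in all charts of a scattering diagram. Recently Lusztig \cite{l2} returned to the problem of reconstructing canonical bases from positive parts of coordinate algebras.

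A.~Berenstein and V.~Retakh \cite{br} extended the calculus of factorizations to $GL_n$ over a skew field. They proposed to build noncommutative total positivity, canonical bases and representations on it. Positive noncommutative Laurent expansions have since been found for several families of functions: the iterates of the Kontsevich map \cite{dk,ls}, arcs on marked surfaces \cite{br2,bhr}, and matrix entries attached to networks and local systems \cite{aos,gk}. These results concern particular functions. They do not say what \emph{all} the positive functions are.

We answer this question for $GL_n$ and every $n$. Let $x=(x_{ij})$ be a generic invertible matrix with noncommuting entries, put $y_{ij}=(-1)^{i+j}(x^{-1})_{ij}$, and let $\OO$ be the ring generated by all $x_{ij}$ and $y_{ij}$. Given indices $r_0,\dots,r_{k+1}$ with $r_s\ne r_{s-1}$ for $1\le s\le k$, form the alternating sum
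\begin{equation}\label{eq:intro}
\sum_{q_1,\dots,q_k}(-1)^{\sum_s (q_s-r_s)}\,x_{r_0q_1}\,y_{q_1q_2}\,x_{q_2q_3}\cdots ,
\end{equation}
where the last of the $k+1$ factors has indices $q_k,r_{k+1}$, and $q_s$ starts at $r_s$ and runs away from $r_{s-1}$. Form also the sums with $x$ and $y$ interchanged. We show that suitable products of these sums make up a basis $\BB$ of $\OO$. Our main result (Theorems \ref{th:main} and \ref{th:rational}) is the following.

\smallskip
\emph{A noncommutative rational function of the entries of $x$ is a Laurent polynomial with nonnegative integer coefficients in the parameters of every factorization of $x$, reduced or not, if and only if it is a sum of elements of $\BB$.}
\smallskip

So the proposal of \cite{sz,fg} does work for noncommutative $GL_n$, and the resulting basis has a closed formula. For elements of $\OO$ and $n\ge 3$ it suffices to test a single reduced factorization. The main properties expected of a canonical basis follow. Multiplication and comultiplication have nonnegative structure constants. The standard symmetries of $GL_n$ permute $\BB$. The basis is compatible with every double Bruhat cell, and it restricts to bases of the noncommutative Borel--Weil modules.

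Two special cases of \eqref{eq:intro} are classical. For unitriangular $x$ these sums are forms of the noncommutative ribbon Schur functions of \cite{gkllrt}. For $k=1$ and commuting entries they are the partial Laplace expansions whose signs were studied by F.~Gantmacher and M.~Krein \cite{gak} and by S.~Fallat and P.~Vishwakarma \cite{fv}. We use the usual planar networks \cite{bfz,fz,aos}, with paths that are allowed to turn back. Our basis belongs to the group itself. We do not treat the larger ring in which the corner quasiminors are inverted.

Here is the plan of the paper.

In Section \ref{sec:functions} we define total positivity and the set $\BB$. Section \ref{sec:expansions} expands the elements of $\BB$ in arbitrary factorization parameters, and Section \ref{sec:examples} gives examples. Section \ref{sec:basis} contains the main theorem for the ring $\OO$ and its consequences. In Section \ref{sec:rational} we pass from $\OO$ to all rational functions. This last step uses the realization theory of I.~Klep and J.~Vol\v ci\v c \cite{kv,v}; the preceding sections are self-contained.

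\section{Regular functions and factorization parameters}
\label{sec:functions}

Fix $n\ge 2$. We write $[a,b]=\{a,a+1,\dots,b\}$ and $\NN=\{0,1,2,\dots\}$, and we denote the matrix units by $E_{ij}$.

\subsection{The coordinate ring}
Let $J=\diag(-1,1,\dots,(-1)^n)$. The \emph{positive inverse} \cite{br} of an invertible matrix $g$ over a ring is $g^\iota=Jg^{-1}J$.

Let $\OO$ be the ring generated by the entries of two $n\times n$ matrices $x=(x_{ij})$ and $y=(y_{ij})$, subject only to the relations
\begin{equation}\label{eq:relations}
xJy=yJx=J .
\end{equation}
They say that $y=x^\iota$. Thus for any ring $R$ the homomorphisms $\OO\to R$ correspond to the matrices $g\in GL_n(R)$. We denote the image of $f\in\OO$ by $f(g)$.

\subsection{Factorizations and total positivity}
A \emph{word} is a finite sequence $\ii=(i_1,\dots,i_m)$ of letters $\pm a$, where $a\in[1,n-1]$. The letter $a$ has \emph{tail} $a$ and \emph{head} $a+1$. The letter $-a$ has tail $a+1$ and head $a$. Both have \emph{level} $a$. The two \emph{sides} of the level $a$ are the sets $[1,a]$ and $[a+1,n]$. Put $E_a=E_{a,a+1}$ and $E_{-a}=E_{a+1,a}$.

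Let $F_\ii$ be the free group on $h_1,\dots,h_n,t_1,\dots,t_m$, and let $h=\diag(h_1,\dots,h_n)$. Define a matrix over the group ring $\ZZ F_\ii$ by
$$
x_\ii=h\,g_1g_2\cdots g_m,\qquad g_l=1+t_lE_{i_l}.
$$
Since $g_l^\iota=g_l$, we have $x_\ii^\iota=g_m\cdots g_2g_1\,h^{-1}$.

Suppose that the negative letters of $\ii$ form a reduced word for $u\in S_n$ and the positive letters form a reduced word for $v\in S_n$. Then $\ii$ is a \emph{double reduced word} for $(u,v)$, and $x_\ii$ is a generic point of the noncommutative double Bruhat cell $G^{u,v}$ of \cite{br}. The longest permutation is denoted by $\wnot$.

\begin{definition}
An element $f\in\OO$ is \emph{totally positive} if $f(x_\ii)\in\NN F_\ii$ for every word $\ii$. A nonzero totally positive element is \emph{indecomposable} if it is not a sum of two nonzero totally positive elements.
\end{definition}

A diagonal factor can always be moved to the left:
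\begin{equation}\label{eq:move}
(1+tE_{pq})\,h=h\,(1+h_p^{-1}th_qE_{pq}).
\end{equation}

\begin{remark}
In \cite{br} each lower elementary factor carries an additional diagonal factor. By \eqref{eq:move} this changes the free generators of $F_\ii$ by a triangular substitution, so the notion of total positivity is not affected.
\end{remark}

\subsection{Standard monomials and the elements $b_M$}
Consider formal monomials in the symbols $x_{ij},y_{ij}$. The \emph{length} of a monomial is the number of its factors. Two consecutive factors are \emph{linked} if they have the form $x_{ij}y_{jk}$ or $y_{ij}x_{jk}$. A \emph{chain} is a nonempty monomial in which all consecutive factors are linked:
\begin{equation}\label{eq:chain}
M=z^0_{r_0r_1}z^1_{r_1r_2}\cdots z^k_{r_kr_{k+1}} ,
\end{equation}
where $z^0,\dots,z^k$ are alternately $x$ and $y$. Every monomial is uniquely a product of maximal chains.

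\begin{definition}
A monomial is \emph{standard} if it has no consecutive factors $x_{ii}y_{ij}$ or $y_{ii}x_{ij}$.
\end{definition}

The chain \eqref{eq:chain} is standard exactly when $r_s\neq r_{s-1}$ for all $s\in[1,k]$. In this case we define levels $a_s$ and diagonal matrices $D_s$, for $s\in[1,k]$, by
\begin{align*}
a_s&=r_s-1, & D_s&=\sum_{q\ge r_s}(-1)^{q-r_s}E_{qq} &&\text{if } r_{s-1}<r_s,\\
a_s&=r_s, & D_s&=\sum_{q\le r_s}(-1)^{q-r_s}E_{qq} &&\text{if } r_{s-1}>r_s.
\end{align*}
Three properties are immediate.

\smallskip
(P1) The index $r_s$ is that element of $\{a_s,a_s+1\}$ which is not on the same side of the level $a_s$ as $r_{s-1}$. Hence standard chains correspond bijectively to arbitrary data $(z^0;\,r_0;\,a_1,\dots,a_k;\,r_{k+1})$.

(P2) The matrix $D_s$ has the entry $1$ in row $r_s$, and it vanishes on the side of $a_s$ which contains $r_{s-1}$.

(P3) If $D_s=\diag(d_1,\dots,d_n)$, then $d_a+d_{a+1}=\delta_{a,a_s}$ for all $a\in[1,n-1]$.

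\begin{definition}
For a standard chain \eqref{eq:chain} put
$$
b_M=\bigl(z^0D_1z^1D_2\cdots D_kz^k\bigr)_{r_0r_{k+1}}\in\OO .
$$
For a standard monomial $M$ with maximal chains $M_1,\dots,M_p$ put $b_M=b_{M_1}\cdots b_{M_p}$. In particular, $b_1=1$. The family of all $b_M$ is denoted by $\BB$.
\end{definition}

\begin{proposition}\label{pr:span}
The family $\BB$ spans $\OO$ over $\ZZ$.
\end{proposition}

\begin{proof}
Let $\OO_{\le k}$ be the span of the monomials of length at most $k$. Fix $z^0,i,j$ and consider the expression
$$
\bigl(z^0C_1z^1\cdots C_kz^k\bigr)_{ij} \pmod{\OO_{\le k}},
$$
which is multilinear in the integer diagonal matrices $C_1,\dots,C_k$. By \eqref{eq:relations} it vanishes if some $C_s$ equals $J$.

The map $\diag(d_1,\dots,d_n)\mapsto(d_a+d_{a+1})_{a}$ identifies the integer diagonal matrices modulo $\ZZ J$ with $\ZZ^{n-1}$. By (P1) and (P3), the values of our expression on tuples of basis vectors of $\ZZ^{n-1}$ are classes of elements $b_M$. Its values at $C_s=E_{r_sr_s}$ are the classes of arbitrary chains. So, modulo shorter monomials, each chain is an integer combination of elements $b_M$, where $M$ is a standard chain with the same $z^0$, the same length and the same outer indices.

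Apply this to every maximal chain of a monomial. The new chains are again unlinked, so their product is a standard monomial. Induction on the length completes the proof.
\end{proof}

\section{Basic expansions in factorization parameters}
\label{sec:expansions}

In this section $\ii=(i_1,\dots,i_m)$ is an arbitrary word.

\subsection{Networks and routes}
The network $\Gamma_\ii$ has vertices $(c,r)$, where $c\in[0,m+1]$ is the \emph{column} and $r\in[1,n]$ is the \emph{row}. The vertices in columns $0$ and $m+1$ are the left and right \emph{terminals}. There are two kinds of edges.

For $c\in[0,m]$ a horizontal edge joins $(c,r)$ and $(c+1,r)$. We say that it lies in the \emph{strip} $c$. In the strip $0$ the edge in row $r$ has weight $h_r$ when traversed to the right and $h_r^{-1}$ when traversed to the left. All other horizontal edges have weight $1$.

For $l\in[1,m]$ the \emph{bridge} $l$ lies in column $l$ and is directed from the tail of $i_l$ to the head of $i_l$. It has weight $t_l$ and level $|i_l|$.

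A \emph{route} is a path of positive length from a terminal to a terminal which uses bridges only in their own direction and never returns at once along the edge it has just used. Horizontal edges may be used in either direction, and any edge may be used many times. Each traversal of a bridge is preceded and followed by a horizontal edge. The traversal is a \emph{turn} if the horizontal direction is reversed, and a \emph{pass} otherwise.

A \emph{system} is a sequence of routes in which no route starts at the terminal where the preceding one ends. Its weight $\wt(\gamma)\in F_\ii$ is the ordered product of the weights of its edges.

\begin{lemma}\label{le:weights}
Distinct systems have distinct weights. In particular, a nonempty system does not have weight $1$.
\end{lemma}

\begin{proof}
Glue all terminals into one base point. The horizontal edges in the strips $1,\dots,m$ form a spanning tree of the resulting graph. Hence the weight identifies its fundamental group with $F_\ii$. A system becomes a based loop without backtracking, and such a loop is determined by its homotopy class. The system is recovered by cutting the loop at the base point.
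\end{proof}

\subsection{Marked routes}
A \emph{marking} of a route is a subset of its passes. Walk along a marked route, and write down the level of each turn once and the level of each marked pass twice. This gives a sequence $a_1,\dots,a_k$. Let $r_0$ and $r_{k+1}$ be the first and last rows of the route. Put $z^0=x$ if the route starts on the left and $z^0=y$ if it starts on the right. By (P1) these data define a standard chain \eqref{eq:chain}, which we call the \emph{type} of the marked route.

\begin{definition}
A marking is \emph{admissible} if each marked pass, recorded in positions $s$ and $s+1$, goes from row $r_s$ to row $r_{s+1}$.
\end{definition}

The empty marking is always admissible. The type of a marked system is the product of the types of its routes. A route ends on the right if $z^k=x$ and on the left if $z^k=y$. Therefore the condition defining a system says precisely that the types of consecutive routes are not linked. The type of a marked system is thus a standard monomial, and its maximal chains are the types of the routes.

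\subsection{The expansion formula}

\begin{theorem}\label{th:expansion}
For every standard monomial $M$ and every word $\ii$,
$$
b_M(x_\ii)=\sum_\gamma \wt(\gamma),
$$
where the sum is over the admissibly marked systems of type $M$ in $\Gamma_\ii$. In particular, $b_M$ is totally positive.
\end{theorem}

\begin{proof}
It suffices to treat a chain \eqref{eq:chain}. The matrix $h$ commutes with every $D_s$. So it contributes only the left factor $h_{r_0}$ if $z^0=x$, and the right factor $h_{r_{k+1}}^{-1}$ if $z^k=y$. The same factors occur in the weight of every route of type $M$. Hence we may assume that $h=1$.

For strips $c,c'\in[0,m]$ put
$$
T(c,c')=\begin{cases} g_{c+1}g_{c+2}\cdots g_{c'} & \text{if } c\le c',\\ g_cg_{c-1}\cdots g_{c'+1} & \text{if } c\ge c'.\end{cases}
$$
The $(p,q)$ entry of $T(c,c')$ is the sum of the weights of the paths without turns from row $p$ of the strip $c$ to row $q$ of the strip $c'$. The matrices $x$ and $y$ are evaluated at $T(0,m)$ and $T(m,0)$.

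\begin{lemma}\label{le:reflection}
Let $D=D_s$ and $a=a_s$. For every strip $c$,
\begin{align*}
T(c,m)\,D\,T(m,0)&=D\,T(c,0)+\sum_{l>c,\ |i_l|=a}T(c,l-1)\,t_lE_{i_l}\,T(l-1,0),\\
T(c,0)\,D\,T(0,m)&=D\,T(c,m)+\sum_{l\le c,\ |i_l|=a}T(c,l)\,t_lE_{i_l}\,T(l,m).
\end{align*}
\end{lemma}

\begin{proof}
For any letter $i$ we have $E_iDE_i=0$, and $E_iD+DE_i=\delta_{|i|,a}E_i$ by (P3). Therefore
$$
g_lDg_l-D=\delta_{|i_l|,a}\,t_lE_{i_l}.
$$
The first sum is now the sum of the successive differences of $T(c,l)DT(l,0)$ for $l=c,\dots,m$. The second is the sum of the successive differences of $T(c,l)DT(l,m)$ for $l=c,\dots,0$.
\end{proof}

For $s\in[0,k]$ let $e_s=m$ if $z^s=x$, and let $e_s=0$ if $z^s=y$. Put
$$
R_s(c)=T(c,e_s)\,D_{s+1}z^{s+1}\cdots D_kz^k .
$$
Then $b_M(x_\ii)$ is the $(r_0,r_{k+1})$ entry of $R_0(m-e_0)$. For $s\in[1,k]$, Lemma \ref{le:reflection} gives
\begin{equation}\label{eq:step}
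R_{s-1}(c)=D_sR_s(c)+\sum_l T(c,l')\,t_lE_{i_l}\,R_s(l').
\end{equation}
Here $l$ runs over the bridges of level $a_s$ between the strips $c$ and $e_{s-1}$, and $l'$ is the strip adjacent to the bridge $l$ on the side of $c$.

Apply \eqref{eq:step} for $s=1,\dots,k$ and expand all matrix products. A term of the result describes a walk. At step $s$ the walk either moves ahead to a bridge of level $a_s$ and turns there, or it reverses its direction on the spot. The second option comes from the summand $D_sR_s(c)$, and we call such a step \emph{idle}. After step $k$ the walk moves to a terminal without turning. Let $p_s$ be the row after step $s$, with $p_0=r_0$. An idle step $s$ contributes the entry of $D_s$ in row $p_{s-1}$.

We claim that in a nonzero term $p_s\in\{a_s,a_s+1\}$ for all $s\ge1$, and that an idle step $s$ contributes $1$ if
\begin{equation}\label{eq:idle}
s\ge 2,\qquad a_{s-1}=a_s,\qquad p_{s-1}=r_s,
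\end{equation}
and $0$ otherwise. We use (P2) and induction on $s$. For $s=1$ the matrix $D_1$ vanishes in row $r_0$. For $s\ge2$ both $p_{s-1}$ and $r_{s-1}$ lie in $\{a_{s-1},a_{s-1}+1\}$. If $a_{s-1}\neq a_s$, they are on the same side of $a_s$, and $D_s$ vanishes there. If $a_{s-1}=a_s$, then $p_{s-1}$ equals $r_{s-1}$ or $r_s$, and the entries of $D_s$ in these rows are $0$ and $1$. In all nonzero cases $p_s\in\{a_s,a_s+1\}$. This proves the claim.

After an idle step $s$ we have $p_s=r_s$, so by \eqref{eq:idle} the next step cannot be idle. Hence every idle step $s$ directly follows a turn at a bridge $l$ from row $r_{s-1}$ to row $r_s$. After these two steps the walk has regained its direction and is in the row of the head of the bridge $l$. It cannot use this bridge from that row, so it crosses column $l$ horizontally. The two steps therefore have the same effect and the same weight as a single pass along the bridge $l$. Replace them by this pass and mark it.

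We obtain an admissibly marked route of type $M$. Conversely, each marked pass of such a route splits into a turn and an idle step satisfying \eqref{eq:idle}. So the nonzero terms are in weight-preserving bijection with the admissibly marked routes of type $M$.
\end{proof}

Marking a pass increases the length of the type by $2$. Together with Lemma \ref{le:weights} this yields the following.

\begin{corollary}\label{cor:triangular}
Let $\gamma$ be an unmarked system of type $M$. The coefficient of $\wt(\gamma)$ in $b_N(x_\ii)$ is the number of admissible markings of $\gamma$ of type $N$. It equals $1$ for $N=M$. For $N\ne M$ it vanishes unless $N$ is longer than $M$.
\end{corollary}

\section{Examples}
\label{sec:examples}

\subsection{The group $GL_2$}
For $n=2$ each $D_s$ is a matrix unit, so $b_M=M$. Take $\ii=(1,-1,1)$ and $M=x_{12}y_{21}x_{11}$. Then
$$
b_M(x_\ii)=h_1(t_1+t_3+t_1t_2t_3)\,t_2\,(1+t_1t_2).
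$$
Five of the six terms come from routes with two turns. For instance, the route of weight $h_1t_3t_2$ turns at the bridges $3$ and $2$. The remaining term $h_1t_1t_2$ comes from a route without turns whose second pass is marked. This term also occurs in $x_{11}=h_1(1+t_1t_2)$.

\subsection{The unipotent subgroup of $GL_3$}
Take $M=x_{12}y_{23}$, so that $b_M=x_{12}y_{23}-x_{13}y_{33}$. For $\ii=(1,2,1)$ and $h=1$ we get
$$
b_M(x_\ii)=x_{12}x_{23}-x_{13}=(t_1+t_3)t_2-t_1t_2=t_3t_2 .
$$
This is one of the positive quasiminors of \cite{br}.

For any $n$, if all letters of $\ii$ are positive, then a route uses one bridge at each of several consecutive levels. Its type prescribes the descents in the sequence of their columns. Theorem \ref{th:expansion} then becomes the description of ribbon Schur functions by descent sets, as in \cite{gkllrt}.

\subsection{Laplace expansions}
For $i<r$ we have
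$$
b_{x_{ir}y_{rj}}=x_{ir}y_{rj}-x_{i,r+1}y_{r+1,j}+\dots\pm x_{in}y_{nj}.
$$
If the entries commute, then $y_{qj}\det x$ is the minor obtained by deleting row $j$ and column $q$. So this element is a tail of a Laplace expansion, divided by $\det x$. Its sign on totally nonnegative matrices is the subject of the inequalities in \cite{gak,fv}.

Longer chains iterate the construction. For $n=4$,
$$
b_{x_{13}y_{32}x_{2j}}=x_{13}y_{32}x_{2j}-x_{13}y_{31}x_{1j}-x_{14}y_{42}x_{2j}+x_{14}y_{41}x_{1j}.
$$

\section{The canonical basis and its properties}
\label{sec:basis}

\subsection{Rich words and taut routes}

\begin{definition}
A word is \emph{rich} if for every $a\in[1,n-1]$ it contains the words
$$
P_a=(-a,\,a,\,a+1,\dots,n-1),\qquad Q_a=(a,\,-a,\,-(a-1),\dots,-1)
$$
and their reverses as subsequences.
\end{definition}

Rich words clearly exist for every $n$. They can be quite short.

\begin{lemma}\label{le:reduced}
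Let $n\ge3$. There is a rich double reduced word of length $4n-6$, and there is a rich double reduced word for $(\wnot,\wnot)$.
\end{lemma}

\begin{proof}
Consider the following word, made of five blocks:
$$
\jj=(n-1,\dots,2;\ -1,\dots,-(n-2);\ 1,-(n-1);\ -(n-2),\dots,-1;\ 2,\dots,n-1).
$$
Its positive letters form a reduced word for the transposition $(1,n)$, and so do its negative letters.

For $a\le n-2$ the word $P_a$ is found in the blocks $2,3,5$, and $P_{n-1}$ is found in the blocks $3,5$. For $a\ge2$ the word $Q_a$ is found in the blocks $1,3,4$, and $Q_1$ is found in the blocks $3,4$. None of these subsequences uses both letters of the third block. The reverse of $\jj$ differs from $\jj$ only in the order of those two letters. Hence $\jj$ is rich.

Finally, $\jj$ extends to a double reduced word for $(\wnot,\wnot)$, and any extension of a rich word is rich.
\end{proof}

An unmarked route of type \eqref{eq:chain} is \emph{taut} if its row changes monotonically from $r_0$ to $r_1$, then from $r_1$ to $r_2$, and so on up to $r_{k+1}$, and for each $s\in[1,k]$ its $s$-th turn is the last step of the passage from $r_{s-1}$ to $r_s$.

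\begin{lemma}\label{le:taut}
{\rm (a)} A taut route has no nonempty admissible marking.

{\rm (b)} If $\ii$ is rich, then every standard chain is the type of a taut route in $\Gamma_\ii$.
\end{lemma}

\begin{proof}
(a) Take a nonempty marking, and let $r'_0,r'_1,\dots$ be the indices of its type. Suppose that the first marked pass is preceded by exactly $s-1$ turns. Then it is recorded in positions $s$ and $s+1$, and $r'_{s-1}=r_{s-1}$. The route is moving monotonically away from $r_{s-1}$ at this moment. By (P1), $r'_s$ is the head of the marked bridge. Admissibility would require $r'_s$ to be its tail.

(b) The sequence of letters of the bridges used by a taut route is determined by the type. Place each turn that ends a rightward motion at the last occurrence of its letter in $\ii$. Place each turn that ends a leftward motion at the first occurrence of its letter. It remains to join these turns.

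Consider a rightward stretch that follows a turn with head $r$. The letter of this turn is $r-1$ or $-r$. The letters of the stretch, including the turn that ends it if there is one, are $r,r+1,\dots$ or $-(r-1),-(r-2),\dots$. In the four cases the combined sequence is a subsequence of one of the words $P_{r-1},P_r,Q_{r-1},Q_r$. So it is a subsequence of $\ii$. It remains one if we move its first letter to the first occurrence of that letter, and its final turn, if any, to the last occurrence. This gives the required stretch.

The stretch before the first turn is treated in the same way, with the first letter omitted. For leftward stretches we use the reverses of $P_a$ and $Q_a$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{th:main}
{\rm (a)} The family $\BB$ is a $\ZZ$-basis of $\OO$.

{\rm (b)} Let $\ii$ be any rich word. For $f\in\OO$ the following are equivalent:
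\begin{enumerate}
\item[(i)] $f$ is totally positive;
\item[(ii)] $f(x_\ii)\in\NN F_\ii$;
\item[(iii)] $f$ is a linear combination of elements of $\BB$ with coefficients in $\NN$.
\end{enumerate}
For $n\ge 3$ these conditions are also equivalent to
\begin{enumerate}
\item[(iv)] $f(x_\jj)\in\NN F_\jj$ for all double reduced words $\jj$ for $(\wnot,\wnot)$.
\end{enumerate}

{\rm (c)} The elements of $\BB$ are exactly the indecomposable totally positive elements of $\OO$.
\end{theorem}

\begin{proof}
By Lemma \ref{le:taut}(b), for every standard monomial $M$ we can choose a system $\gamma_M$ of type $M$ in $\Gamma_\ii$ consisting of taut routes. Lemma \ref{le:taut}(a) and Corollary \ref{cor:triangular} show that
\begin{equation}\label{eq:dual}
\text{the coefficient of $\wt(\gamma_M)$ in $b_N(x_\ii)$ is $\delta_{MN}$.}
\end{equation}
So the $b_M$ are linearly independent, and (a) follows from Proposition \ref{pr:span}.

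The implication (i)$\Rightarrow$(ii) is trivial. If $f=\sum c_Mb_M$, then $c_M$ is the coefficient of $\wt(\gamma_M)$ in $f(x_\ii)$, which gives (ii)$\Rightarrow$(iii). Theorem \ref{th:expansion} gives (iii)$\Rightarrow$(i). Condition (iv) follows from (i), and by Lemma \ref{le:reduced} it implies (ii) for a suitable rich word. Part (c) is a consequence of (a) and (b).
\end{proof}

By part (c), the basis $\BB$ is independent of the choices made in Section \ref{sec:functions}. We call it the \emph{canonical basis} of $\OO$.

\begin{remark}
For $n=2$ reduced words are not enough. Put $\alpha_k=(x_{12}y_{21})^kx_{11}$ and $\beta_k=(x_{21}y_{12})^kx_{22}$. For the word $(1,-1)$ the element $\alpha_0-\alpha_1+\alpha_2$ takes the value $h_1(1+(t_1t_2)^3)$. For the word $(-1,1)$ the element $\beta_0-\beta_1+\beta_2$ takes the value $h_2(1+(t_1t_2)^3)$. Hence
$$
(\alpha_0+\alpha_2)\beta_1+\alpha_1(\beta_0+\beta_2)-\alpha_1\beta_1
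$$
satisfies (iv) but not (iii).
\end{remark}

The theorem can be restated for real matrices. Consider the block matrices obtained from the $x_\ii$ by substituting real $d\times d$ matrices for the parameters, so that all $t_l$ and $h_r^{\pm1}$ have nonnegative entries. Call them \emph{positively factorizable}. For $d=1$ they are the invertible totally nonnegative matrices (see \cite{fz}).

\begin{corollary}
Let $f\in\RR\otimes\OO$. The matrix $f(g)$ has nonnegative entries for all $d$ and all positively factorizable $g$ if and only if all coefficients of $f$ in the basis $\BB$ are nonnegative.
\end{corollary}

\begin{proof}
Sufficiency follows from Theorem \ref{th:expansion}, since weights of systems contain no $t_l^{-1}$. For necessity let $\ii$ be rich. Free groups are residually finite, so the support of $f(x_\ii)$ maps injectively to a finite quotient of $F_\ii$. Substitute the permutation matrices of the regular representation of this quotient. Every coefficient of $f(x_\ii)$ then appears as an entry of $f(g)$, and we conclude by \eqref{eq:dual}.
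\end{proof}

\subsection{Multiplication, comultiplication and symmetries}
Matrix multiplication defines a homomorphism $\Delta\colon\OO\to\OO*\OO$ to the free product, given by $f\mapsto f(x'x'')$. Composing it with $\OO*\OO\to\OO\otimes\OO$ makes $\OO$ a bialgebra.

The ring $\OO$ has an automorphism $\iota$ which interchanges $x_{ij}$ and $y_{ij}$. It has an automorphism $\sigma$ which replaces each index $i$ by $n+1-i$. It also has an antiautomorphism $\tau$ which transposes both $x$ and $y$.

\begin{corollary}\label{cor:structure}
{\rm (a)} The product of two elements of $\BB$ is a sum of elements of $\BB$.

{\rm (b)} The alternating products of elements of the two copies of $\BB\setminus\{1\}$ form a basis of $\OO*\OO$. For $b\in\BB$ the element $\Delta(b)$ is a sum of such products. Its image in $\OO\otimes\OO$ is a sum of elements $b'\otimes b''$ with $b',b''\in\BB$.

{\rm (c)} The maps $\iota$, $\sigma$ and $\tau$ permute $\BB$.
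\end{corollary}

\begin{proof}
(a) A product of totally positive elements is totally positive.

(b) The alternating products span $\OO*\OO$. Evaluate $x'$ and $x''$ at two copies of $x_\ii$ with independent parameters, where $\ii$ is rich. The values lie in $\ZZ[F_\ii*F_\ii]$. By Lemma \ref{le:weights}, $b_M(x_\ii)$ has no constant term if $M\neq1$. The normal form in a free product of groups and \eqref{eq:dual} now show that the coefficient of any alternating product $b_{M_1}b_{M_2}\cdots$ can be read off as the coefficient of $\wt(\gamma_{M_1})\wt(\gamma_{M_2})\cdots$. This proves linear independence.

By \eqref{eq:move}, the product of the two copies of $x_\ii$ is a specialization of $x_{(\ii,\ii)}$ whose parameters are group elements. So the value of $\Delta(b)$ has nonnegative coefficients. The last assertion follows from this and (a).

(c) Let $\rho$ be the antiautomorphism of $\ZZ F_\ii$ which fixes the generators. The values of $\iota(f)$, $\sigma(f)$ and $\tau(f)$ at $x_\ii$ are $f(x_\ii^\iota)$, $f(\wnot x_\ii\wnot)$ and $\rho\bigl(f(\rho(x_\ii)^T)\bigr)$. Each of the three arguments of $f$ is a product of elementary matrices and a diagonal matrix, with parameters in $F_\ii$. By \eqref{eq:move} the three involutions preserve total positivity. Hence they preserve the set of indecomposable elements.
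\end{proof}

Invariance under $\tau$ is not visible in the definition of $b_M$, which reads $M$ from left to right.

\subsection{Restriction to double Bruhat cells}

\begin{theorem}\label{th:cells}
For every word $\ii$ the nonzero values $b_M(x_\ii)$ are linearly independent. In particular, for all $u,v\in S_n$ the ideal of elements of $\OO$ vanishing at a generic point of $G^{u,v}$ is spanned by a subset of $\BB$. The remaining elements of $\BB$ form a basis of the quotient.
\end{theorem}

\begin{proof}
We first show that if $b_M(x_\ii)\neq0$, then $\Gamma_\ii$ contains an \emph{unmarked} system of type $M$. By Theorem \ref{th:expansion} it contains an admissibly marked one, and we remove the marks one at a time.

Consider a marked pass along a bridge $l$, recorded in positions $s$ and $s+1$ of its route. It goes from row $r_s$ to row $r_{s+1}$. Earlier the route visited the row $r_{s-1}$, either at its start or on the bridge recorded in position $s-1$. The rows $r_{s-1}$ and $r_s$ lie on different sides of $a_s$. Hence $\Gamma_\ii$ has a bridge $l^*$ of level $a_s$ with head $r_s$, and its tail is $r_{s+1}$.

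Replace the marked pass by the following detour. Traverse $l$, go along row $r_{s+1}$ to column $l^*$, traverse $l^*$, return along row $r_s$ to column $l$, and traverse $l$ again. The traversal of $l^*$ is a turn, and so is exactly one of the two traversals of $l$. The type is therefore unchanged, the other marks remain admissible, and there is one mark fewer.

Now suppose that $\sum c_Mb_M(x_\ii)=0$ is a nontrivial relation among the nonzero values. Choose $M$ of maximal length with $c_M\neq0$, and an unmarked system $\gamma$ of type $M$. By Corollary \ref{cor:triangular} the coefficient of $\wt(\gamma)$ in the sum is $c_M$, a contradiction.
\end{proof}

\subsection{Canonical bases in representations}
Let $\OO^{U^-}$ be the subring of those $f\in\OO$ for which $f((1+tE_{-a})x)=f(x)$ in $\OO*\ZZ[t]$ for all $a\in[1,n-1]$. Its commutative counterpart is the sum of all irreducible representations of $GL_n$. The entries $x_{1j}$ and $y_{in}$ belong to $\OO^{U^-}$. We call a monomial \emph{extreme} if it involves only these symbols.

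\begin{theorem}\label{th:invariants}
The elements $b_M$, where $M$ is an extreme standard monomial, form a basis of $\OO^{U^-}$.
\end{theorem}

\begin{proof}
The extreme chains are $x_{1j}$, $y_{in}$ and $x_{1r}y_{rn}$. For each standard one, $b_M$ is a combination of extreme monomials, so it is invariant. It remains to show that an invariant $f=\sum c_Mb_M$ in which no extreme $M$ occurs is zero.

Suppose otherwise, and choose $M$ of maximal length with $c_M\ne0$. Take an unmarked system of type $M$ for a rich word $\ii$. Since $M$ is not extreme, there are a level $a$ and a route of the system which does one of three things. It starts at the left terminal in row $a+1$, or it ends at the left terminal in row $a$, or it has a turn of level $a$ that ends a leftward motion.

Pass to the word $\ii'=(-a,a,\ii)$, extending all routes horizontally. We modify the chosen route so that it uses the new bridge $1$. In the first case, let it begin by passing the bridges $1$ and $2$. In the second case, let it end by passing the bridges $2$ and $1$. In the third case, let it continue to the left instead of turning, turn at the bridge $1$ and come back. On either leg of this detour it passes the bridge $2$ if it has to get from row $a$ to row $a+1$.

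The new system is unmarked, it has type $M$, and its weight involves $t_1$. By Corollary \ref{cor:triangular} this weight has the coefficient $c_M\ne0$ in $f(x_{\ii'})$. But $f(x_{\ii'})$ does not depend on $t_1$, by invariance and \eqref{eq:move}.
\end{proof}

Let $w$ be a finite sequence of the two symbols $x,y$. Denote by $V_w\subset\OO^{U^-}$ the span of the extreme monomials which become $w$ when the indices are erased. It is a right comodule over $\OO$, because the comultiplication sends $x_{1j}$ to $\sum_k x_{1k}\otimes x_{kj}$ and $y_{in}$ to $\sum_k y_{kn}\otimes y_{ik}$. These are the Borel--Weil modules of $\OO$; compare the induced modules for a related Hopf algebra in \cite{rv}. For example, $V_x$ and $V_y$ are the vector representation and its dual, and $V_{xy}$ has rank $n^2-1$.

\begin{corollary}
We have $\OO^{U^-}=\bigoplus_w V_w$. The set $\BB\cap V_w$ is a basis of $V_w$, and all matrix coefficients of $V_w$ in this basis are totally positive.
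\end{corollary}

\begin{proof}
Since $(xJy)_{1n}=0$, the products $x_{1r}y_{rn}$ with $r\in[1,n]$ have the same span as the elements $b_{x_{1r}y_{rn}}$ with $r\in[2,n]$. So $V_w$ is spanned by the $b_M$ for the extreme standard monomials $M$ of pattern $w$. Now apply Theorem \ref{th:invariants} and Corollary \ref{cor:structure}(b).
\end{proof}

\section{Totally positive rational functions}
\label{sec:rational}

The quasiminors of \cite{br} are rational functions, and most of them do not lie in $\OO$. We now show that passing to rational functions produces no new totally positive elements.

Let $\KK$ be the free skew field over $\CC$ generated by the $x_{ij}$. We use its description by matrix evaluations, as in \cite{kv}. An element is represented by a rational expression that is defined on some tuple of complex square matrices. Two expressions are identified if they agree wherever both are defined. The free skew field on the parameters $h_r,t_l$ contains $\CC F_\ii$.

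Call a word \emph{full} if it contains a double reduced word for $(\wnot,\wnot)$ as a subsequence. Substituting $d\times d$ matrices for the parameters gives a morphism
$$
\mu_{\ii,d}\colon GL_d(\CC)^{n+m}\to GL_{nd}(\CC).
$$
For a full word this morphism is dominant. For $d=1$ this follows from \cite{fz}. For general $d$, its differential at a scalar point is the differential of $\mu_{\ii,1}$ tensored with the identity map of $Mat_d(\CC)$. Therefore $f(x_\ii)$ is a well-defined rational function of the parameters for every $f\in\KK$ and every full word $\ii$. Applying \eqref{eq:dual} to a word that is both full and rich, we see that $\CC\otimes\OO$ embeds in $\KK$.

\begin{theorem}\label{th:rational}
Let $f\in\KK$.

{\rm (a)} We have $f(x_\ii)\in\CC F_\ii$ for all full words $\ii$ if and only if $f\in\CC\otimes\OO$.

{\rm (b)} We have $f(x_\ii)\in\NN F_\ii$ for all full words $\ii$ if and only if $f$ is a linear combination of elements of $\BB$ with coefficients in $\NN$.
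\end{theorem}

We need two known results. A \emph{monic pencil} centered at a complex matrix $g=(g_{ij})$ is a matrix $L=1-\sum A_{ij}(x_{ij}-g_{ij})$ with $A_{ij}\in Mat_N(\CC)$. If $f\in\KK$ has an expression defined at $g$, then $f=c^TL^{-1}c'$ for some such $L$ and some $c,c'\in\CC^N$. This \emph{realization} is \emph{minimal} if $N$ is as small as possible.

\begin{proposition}[Vol\v ci\v c \cite{v}]\label{pr:volcic}
Let $L$ be the pencil of a minimal realization of $f$, and let $X$ be a tuple of $d\times d$ matrices. Suppose that for every $e\ge1$ the rational map defined by $f$ on tuples of $de\times de$ matrices is regular at $X^{\oplus e}$. Then $L(X)$ is invertible.
\end{proposition}

\begin{proposition}[{Klep--Vol\v ci\v c \cite[Theorem A]{kv}}]\label{pr:kv}
Let $L,L'$ be monic pencils with the same center. Let $\mathcal A,\mathcal A'$ be the possibly nonunital algebras generated by their coefficients $A_{ij},A'_{ij}$. Suppose that $L(X)$ is invertible for every matrix tuple $X$ for which $L'(X)$ is invertible. Then $A'_{ij}\mapsto A_{ij}$ induces a homomorphism $\mathcal A'/\rad\mathcal A'\to\mathcal A/\rad\mathcal A$.
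\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:rational}]
(a) Elements of $\CC\otimes\OO$ obviously have Laurent expansions. Conversely, suppose that $f$ has them.

Gaussian elimination with adjacent rows and columns factors a generic matrix along a certain double reduced word $\ii$ for $(\wnot,\wnot)$; see \cite[Sections 2 and 5]{br}. It gives rational expressions for the parameters which are defined and nonzero at a generic $g\in GL_n(\CC)$. Substitute them into the Laurent polynomial $f(x_\ii)$. The result is an expression for $f$ which is defined at $g$. Let $f=c^TL^{-1}c'$ be a minimal realization centered at $g$.

The image of $\mu_{\ii,d}$ contains a dense open subset $\Omega$ of $GL_{nd}(\CC)$, and $\Omega\cdot\Omega=GL_{nd}(\CC)$. By \eqref{eq:move} the morphism $\mu=\mu_{(\ii,\ii),d}$ is surjective. Write an entry of the rational map defined by $f$ on $GL_{nd}(\CC)$ as a fraction $P/Q$ in lowest terms, where $P$ and $Q$ lie in the factorial ring $\CC[GL_{nd}]$. Since $f(x_{(\ii,\ii)})$ is a Laurent polynomial, $P\circ\mu$ is a multiple of $Q\circ\mu$. So $P$ vanishes wherever $Q$ does, and $Q$ must be a unit.

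Thus $f$ is regular on $GL_{nd}(\CC)$ for every $d$. By Proposition \ref{pr:volcic}, $L(X)$ is invertible for every invertible block matrix $X$.

Apply Proposition \ref{pr:kv} to $L$ and the monic pencil $L'=g^{-1}x$. The coefficients $A'_{ij}=-g^{-1}E_{ij}$ span $Mat_n(\CC)$. Each composition factor of the $\mathcal A$-module $\CC^N$ is annihilated by $\rad\mathcal A$, so it is a module over $Mat_n(\CC)$. Either the action is zero or the module is the standard one. Hence $L$ is conjugate to a block triangular matrix whose diagonal blocks are $1$ or $g^{-1}x$. Such a matrix is invertible over $\CC\otimes\OO$, and so $f\in\CC\otimes\OO$.

(b) Sufficiency is Theorem \ref{th:expansion}. For necessity, use (a) to write $f=\sum c_Mb_M$ with $c_M\in\CC$, and take a word $\ii$ that is full and rich. By \eqref{eq:dual}, every $c_M$ is a coefficient of $f(x_\ii)$. Hence $c_M\in\NN$.
\end{proof}

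\begin{remark}
Nonreduced words are essential in Theorem \ref{th:rational}. For every double reduced word for $(\wnot,\wnot)$ the corner entry $x_{1n}$ is a single monomial in the parameters. So $x_{1n}^{-1}$ has a positive Laurent expansion for all these words, although it does not lie in $\OO$.
\end{remark}

\end{document}
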